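\documentclass{amsart}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\wh}{\widehat}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Trans}{\mathrm{Trans}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\inv}{\mathrm{inv}}
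\newcommand{\reg}{\mathrm{reg}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\GL}{\mathrm{GL}}

\title[Hecke operators on the twistor line]{Hecke operators on the twistor line and the Kottwitz conjecture for real groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every quasi-split real reductive group $G$, we determine the Hecke operators on the Grothendieck group of sheaves on the stack of parabolic $G$-bundles on the twistor line. The endoscopic transfers of a stable character, taken over the full Kottwitz set $B(G)$, form a Hecke eigenvector whose eigenvalue and monodromy are given by the $L$-parameter. We compute these transfers completely, as Euler integrals over the parabolic reductions of the parameter. This yields an Archimedean Kottwitz conjecture for all parameters and all strata, in which the $B(G)$-parametrization of Bertoloni Meli and Oi describes the diagonal of the Hecke action.
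\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a quasi-split connected reductive group over $\R$ with a Whittaker datum $\mf w$. An element $b$ of the Kottwitz set $B(G)$ determines a standard parabolic subgroup $Q=LN$ and an inner form $G_b$ of $L$. An irreducible representation $\pi$ of $G_b(\R)$ therefore has an $L$-parameter $\phi_\pi\in\Phi(G)$, and we write $\Pi_\phi(G_b)$ for the set of $\pi$ with $\phi_\pi=\phi$. Bertoloni Meli and Oi \cite{BMO} extend the refined local Langlands correspondence to a bijection
\[
\iota_{\mf w}\colon \coprod_{b\in B(G)}\Pi_\phi(G_b)\longrightarrow \Irr(S_\phi),\qquad S_\phi=Z_{\wh G}(\phi).
\]
Their construction applies to any local field and is guided by the conjectures of Fargues and Scholze \cite{FS}. For $p$-adic groups they also define a transfer $\Trans_H^{G_b}$ from an endoscopic group $H$, which should describe the stalks of Hecke eigensheaves, and they compute its ``regular part''. They leave open the rest of the transfer, its Archimedean analogue, and the relation of $\iota_{\mf w}$ to the geometry of $\Bun_G$. In this paper we settle these questions over $\R$, on the level of Grothendieck groups.

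Over $\R$ the role of the Fargues--Fontaine curve is played by the twistor line $X$, the conic without real points \cite{BZN,Sch}. We work in the Betti setting of Ben-Zvi and Nadler. Thus we fix an infinitesimal character $\lambda$ and consider $\lambda$-twisted sheaves on the stack of $G$-bundles on $X$ with a flag at a point $\infty$. Using the construction of Kashiwara and Schmid on each stratum, we attach to such a sheaf an element of
\[
\mc K_\lambda:=\prod_{b\in B(G)}K(G_b)_\lambda .
\]
Here $K(G_b)_\lambda$ is the complex span of the irreducible characters of $G_b(\R)$ whose infinitesimal character lies over $\lambda$. A representation $V$ of ${}^LG$ gives a Hecke functor at each point of the M\"obius band $X\smallsetminus\{\infty\}$. Taking the trace of the $n$-th power of its monodromy around the band, we obtain an operator $T_V^{(n)}$ on $\mc K_\lambda$.

On the Galois side, write a parameter as $\phi(z)=z^\lambda\bar z^{\lambda'}$ on $\C^\times\subset W_\R=\C^\times\sqcup\C^\times j$, and put $y=\exp(\pi i\lambda)\phi(j)$ as in \cite{ABV}. A semisimple element $s\in S_\phi$ gives an endoscopic group $H$, a parameter $\phi_H$, and a stable standard character $S\Theta_{\phi_H}$. Our first result is the following.

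\begin{theorem}[See \S\ref{s:construction}, \S\ref{s:monodromy}]\label{thm:eigen}
For every $L$-parameter $\phi$ and every semisimple $s\in S_\phi$, the element $\mc F_{\phi,s}:=(\Trans_H^{G_b}S\Theta_{\phi_H})_{b\in B(G)}$ of $\mc K_\lambda$ satisfies
\[
T_V^{(n)}\mc F_{\phi,s}=\tr(sy^n\mid V)\,\mc F_{\phi,s}\qquad\text{for all $V$ and all $n\in\Z$.}
\]
\end{theorem}

The transfer is defined as in \cite{BMO}, with the modulus twist omitted and with $\mf n$-homology in place of the Jacquet module; see \eqref{eq:trans}. Our second result computes it. Let $\mc P_Q$ be the variety of conjugates of $\wh Q^{\op}$ in $\wh G$. If $\wh P\in\mc P_Q$ is normalized by $y$ and $s$, then projection to its Levi quotient gives $\phi_{\wh P}\in\Phi(L)$ and $s_{\wh P}\in S_{\phi_{\wh P}}$ (\S\ref{ss:reductions}). Let $[\pi]$ be the character of the standard module of $\pi$, multiplied by the Kottwitz sign $e(G_b)$. Let $\tau_\pi$ be the representation of the centralizer group attached to $\pi$ by the basic correspondence for $L$.

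\begin{theorem}[See \S\ref{s:eci}]\label{thm:eci}
For every $b\in B(G)$ we have
\[
\Trans_H^{G_b}S\Theta_{\phi_H}=\int_{\mc P_Q^{y,s}}\ \sum_{\pi}\tr(s_{\wh P}\mid\tau_\pi)\,[\pi],
\]
where the integral is with respect to the Euler characteristic and $\pi$ runs over the $L$-packet of $\phi_{\wh P}\in\Phi(L)$ on $G_b$.
\end{theorem}

For $s=1$ this expresses stable characters on non-elliptic Cartan subgroups, and in particular Harish-Chandra's stable discrete series constants, through the flag varieties of $\wh G$.

The parameters with infinitesimal character $\lambda$ are the orbits on a variety of \cite{ABV}, so they carry a closure order $\le$. The two theorems above determine the Hecke operators completely, and they give the following form of the Kottwitz conjecture.

\begin{theorem}[See \S\ref{s:kottwitz}]\label{thm:kottwitz}
Let $b,b'\in B(G)$, let $\pi,\pi'$ be irreducible representations of $G_b(\R)$, $G_{b'}(\R)$, and let $m(\pi',\pi)$ be the coefficient of $[\pi']$ in $T_V^{(n)}[\pi]$.
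\begin{enumerate}
\item We have $m(\pi',\pi)=0$ unless $\phi_{\pi'}\le\phi_\pi$.
\item If $\phi_\pi=\phi_{\pi'}=\phi$ and $S_\phi$ is abelian (for instance, if $\lambda$ is regular), then
\[
m(\pi',\pi)=\tr\bigl(y^n\bigm|\Hom_{S_\phi}(\iota_{\mf w}(\pi),V\otimes\iota_{\mf w}(\pi'))\bigr).
\]
\item For any $\phi=\phi_{\pi'}$, the numbers $m(\pi',\pi)$ with $\phi_\pi=\phi$ are characterized by
\[
\sum_{\pi}m(\pi',\pi)\langle\pi,s\rangle_{\reg}=\tr(sy^n\mid V)\langle\pi',s\rangle_{\reg}\qquad(s\in S_\phi\text{ semisimple}),
\]
where $\langle\pi,s\rangle_\reg$ is the regular pairing \eqref{eq:reg}.
\end{enumerate}
\end{theorem}

We now describe the earlier work. For $p$-adic groups, Hansen, Kaletha and Weinstein \cite{HKW} compute Hecke operators between basic strata on elliptic elements. They deduce the Kottwitz conjecture for discrete parameters, without the Weil group action and up to a non-elliptic error. Our formula \eqref{eq:lefschetz} is modelled on theirs. Theorem \ref{thm:eigen} is the real counterpart of the averaging formula of Shin \cite{Shin} and Bertoloni Meli \cite{BM}, whose link with eigensheaves is explained in \cite{Ham}. The idea that endoscopy diagonalizes Hecke operators also appears, for elliptic $p$-adic characters, in \cite{KV}. Bundles on $X$ and their Langlands duality are studied in \cite{CY1,CY2,Chen}, and Scholze \cite{Sch} treats the Lubin--Tate case for $\GL_2$. Other formulas for discrete series constants are given in \cite{Herb,GKM}.

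Our method is to regard a sheaf as an automorphic function for the function field of $X$, with Euler characteristics in place of point counts. Every closed point of $X$ is complex and $\chi(\C)=1$, so the local Hecke algebras behave as if $q=1$. The character formula of Schmid and Vilonen \cite{SV} then says that Harish-Chandra characters are constant terms of automorphic functions, and Hecke operators act on constant terms by translations.

All three theorems are unconditional. They concern Grothendieck groups only. We do not construct eigensheaves, and we do not prove a comparison between the Betti category and the analytic category of \cite{Sch}.

\section{Preliminaries}

Let $\Gamma=\{1,\sigma\}$ be the Galois group of $\R$. Fix a splitting of $G$ with Borel pair $(T,B_0=TN_0)$, Weyl group $W$, and half-sum of positive roots $\rho$. We write ${}^LG=\wh G\rtimes\{1,j\}$, passing to the Weil form when endoscopic embeddings occur. Infinitesimal characters are represented in $X^*(T)_\C=\Lie\wh T$. A Borel subgroup $B\subset G_\C$ has a canonical map $\gamma\mapsto\gamma_B$ onto $T(\C)$, and we use the same subscript for cocharacters. Put $d(t)=\prod_{\alpha>0}(1-\alpha(t)^{-1})$ and let $D_G$ be the Weyl discriminant. The split center of a Levi subgroup $M$ is $A_M$. Virtual characters have complex coefficients.

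Let $S\subset G$ be a maximal torus over $\R$. Each $\gamma\in S(\R)$ is a product $\gamma_e\gamma_h$, with $\gamma_e$ in the maximal compact subgroup $S_c$ and $\gamma_h$ hyperbolic. Let $S(\R)'$ be the set on which no real root equals $1$. For $\gamma\in S(\R)'$, let $U_\gamma$ be the unipotent $\R$-subgroup of $G$ whose roots are the real roots $\alpha$ with $0<\alpha(\gamma)<1$. It commutes with $\gamma_e$. We call $\gamma_e$ \emph{generic} if no non-real root is trivial on it; such elements are dense in $S_c$. We say that an element \emph{contracts} a vector space if its eigenvalues there have absolute value less than $1$.

\subsection{Euler integration}
For a constructible function $\varphi$ on a semialgebraic set $Y$, put $\int_Y\varphi=\sum_a a\,\chi(\varphi^{-1}(a))$, where $\chi$ is the Euler characteristic with compact supports. Thus $\chi(\R)=-1$ and $\chi(\C)=1$. We use Fubini's theorem and two further standard facts.
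\begin{itemize}
\item (Localization.) If $\varphi$ is invariant under a compact or complex torus, then $\int_Y\varphi$ equals the integral over the fixed locus.
\item (Lefschetz.) If $\gamma$ is a finite order automorphism of $Y$ and of a constructible complex $\mc A$, then $\tr(\gamma\mid R\Gamma_c(Y,\mc A))=\int_{Y^\gamma}\tr(\gamma\mid\mc A)$, the integrand being the trace on stalks.
\end{itemize}

\subsection{Review of the Kottwitz set and the twistor line}
The curve $X$ is $\mathbb P^1_\C$ with the real structure $z\mapsto-1/\bar z$. Let $F$ be its function field, and let $\mathbb O\subset\A$ be the integral adeles and the adeles. We choose a complex point over each closed point $x$, so that $F_x\cong\C((t))$, and we let $\varpi_x$ be the inverse of a uniformizer. At $\infty$ we take $\varpi=\varpi_\infty=z$. The field $F$ has cohomological dimension one, so torsors under connected linear groups over $F$ are trivial.

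There is a functor from Kottwitz's algebraic cocycles to bundles on $X$, compatible with homomorphisms of groups, which induces a bijection $b\mapsto\mc E_b$ from $B(G)$ to $H^1(X,G)$ (\cite{Sch}, \cite[\S5]{CY1}). For a torus $S$ both sides are $X_*(S)_\Gamma=X^*(\wh S^\Gamma)$. We choose signs so that $\nu$ corresponds to the adele $\varpi_x^\nu$, for any $x$. If $b$ has Newton point $\nu_b$, with standard parabolic $Q=LN$, then $\Aut(\mc E_b)$ is the semidirect product of $G_b(\R)$ and a unipotent group. The latter acts on the fiber at $\infty$ through $N(\C)$.

A \emph{parabolic bundle} is a pair $E=(\mc E,\beta)$ of a $G$-bundle and a Borel reduction of its fiber at $\infty$. Parabolic bundles form the groupoid $G(F)\backslash\mc G$, where
\[
\mc G=G(\A)\Big/\Bigl(\Iw\times\prod_{x\neq\infty}G(\mc O_x)\Bigr)
\]
and $\Iw$ is the Iwahori subgroup at $\infty$. The flag gives a homomorphism $\gamma\mapsto\gamma_\beta$ from $\Aut(E)$ to $T(\C)$. Let $g_B\in\mc G$ be the trivial bundle with flag $B$. For $\gamma\in G(\R)$ strongly regular with centralizer $S$ and $\nu\in X_*(S)$, let $(\gamma,\nu)$ denote the bundle $\varpi^\nu$ together with its automorphism $\gamma$.

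\begin{lemma}\label{lem:points}
\begin{enumerate}
\item The group $\Aut(E)$ is the group of real points of a connected solvable group. If $S'$ is a maximal torus of it, then $(E,S')\cong(\varpi^\nu g_B,S)$ for some maximal torus $S\subset G$, some $B\supset S$ and some $\nu\in X_*(S)$.
\item Every bundle with a strongly regular automorphism is isomorphic to some $(\gamma,\nu)$. We have $(\gamma,\nu)\cong(\gamma',\nu')$ if and only if $\gamma,\gamma'$ are stably conjugate and $\nu=\nu'+\inv(\gamma,\gamma')$ in $B(S)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Over $\C$, $E$ becomes a bundle on $\mathbb P^1$ with flags at $0$ and $\infty$. By the Birkhoff decomposition its automorphism group is an extension of $T$ by a unipotent group. A generic trivialization therefore embeds $S'_F$ as a maximal torus of $G_F$. The geometric conjugacy class of this embedding is Galois stable, so it contains an embedding defined over $\R$ \cite[Corollary 2.2]{Kot}. The two embeddings are conjugate under $G(F)$, as $H^1(F,S')=0$. Since $\mc G^S=\bigcup_{B\supset S}S(\A)g_B$, this proves (1).

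Every automorphism fixes a flag, which gives the first claim of (2). If $\gamma'=g\gamma g^{-1}$ with $g\in G(\C)$, then $g$ identifies a cocycle of class $\nu'$ with one of class $\nu'+\inv(\gamma,\gamma')$. Finally, an isomorphism $(\gamma,\nu)\cong(\gamma,\nu')$ is given by an element of $S(F)$.
\end{proof}

\subsection{Characters of real groups}
We recall four results on a virtual character $\Theta$ of $G(\R)$. They do not require $G$ to be quasi-split.

\smallskip\noindent(C1) \cite{HC,Hir}. Suppose that $\Theta$ has regular infinitesimal character $\lambda$. On a maximal torus $S$ we have $\Theta(\gamma)=\sum_{B\supset S}c(B,\gamma)/d(\gamma_B)$, for unique functions $c(B,\cdot)$ on $S(\R)'$ which are locally multiples of $\gamma_B^{\lambda-\rho}$. If $\Theta$ vanishes on all maximal tori of smaller split rank, then by the matching conditions each $c(B,\cdot)$ is a locally constant sign times an analytic function on $S(\R)$.

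\smallskip\noindent(C2) \cite[Theorem 3.6]{HS}. For $Q=LN$, put $J_Q=\delta_Q^{-1/2}\sum_i(-1)^iH_i(\mf n,-)$. Then $|D_G|^{1/2}\Theta=|D_L|^{1/2}J_Q\Theta$ on the regular elements of $L(\R)$ which contract $\mf n$.

\smallskip\noindent(C3) If $\Theta=\Ind_M^G\Theta_M$ (normalized induction) and $\gamma\in S(\R)$ is regular, then $(|D_G|^{1/2}\Theta)(\gamma)=\sum_g(|D_M|^{1/2}\Theta_M)(g\gamma g^{-1})$. The sum is over the cosets $g\in M(\R)\backslash G(\R)$ with $gSg^{-1}\subset M$.

\smallskip\noindent(C4) \cite{KS}, \cite[(2.18), \S5]{SV}. Let $f$ be a $G(\R)$-invariant function of pairs $(B,\gamma)$ with $\gamma\in B\cap G(\R)$, such that each $f(B,\cdot)$ is a linear combination of characters with differential $\lambda-\rho$. Then
\begin{equation}\label{eq:SV}
\gamma\longmapsto\sum_{B\ni\gamma}\frac{(\gamma_h)_B^{\lambda-\rho}}{d(\gamma_B)}\int_{U_\gamma(\C)\cdot B}f(B',\gamma_e)
\end{equation}
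is a virtual character with infinitesimal character $\lambda$, and every such virtual character has this form.

\smallskip
In \cite{SV}, $f$ is the trace function of a twisted equivariant sheaf on the flag variety, and the numerator is the trace of $\gamma$ on the compactly supported cohomology of the cell contracted to $B$. When $\gamma_e$ is generic of finite order, the Lefschetz formula turns this into \eqref{eq:SV}. The opposite choice of positive roots in \cite{SV} only multiplies $f$ by a sign and an algebraic character.

\section{Characters of sheaves on $\Bun_G$}

\subsection{The Grothendieck group and Hecke operators}

\begin{definition}
Let $\mc M_\lambda$ be the space of isomorphism invariant functions $f(E,\gamma)$, for $E$ a parabolic bundle and $\gamma\in\Aut(E)$, such that
\begin{equation}\label{eq:rule}
f(E,\gamma\exp Z)=e^{(\lambda-\rho)(Z_\beta)}f(E,\gamma)\qquad(Z\in\Lie\Aut(E)).
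\end{equation}
We put $\mc M=\bigoplus_\lambda\mc M_\lambda$.
\end{definition}

The irreducible $\lambda$-twisted local systems on the point $E$ are the characters of $\Aut(E)$ with differential $\lambda-\rho$. Taking traces on stalks therefore identifies $\mc M_\lambda$ with the complexified Grothendieck group of twisted sheaves, infinite support being allowed. An algebraic family of parabolic bundles meets finitely many isomorphism classes, and the locus where two families are isomorphic is semialgebraic. This makes all integrands below constructible.

An element of $\mc M_\lambda$ is determined by its values at \emph{elliptic} $\gamma$, meaning those which lie in a compact subgroup. Let $V$ be a representation of $\wh G$ and let $x\ne\infty$. Write $\Gr_x(g)\subset\mc G$ for the Grassmannian of modifications of $g$ at $x$. It carries the Satake sheaf $\IC_V$, which we shift so that it lies in even degrees. Its stalk at a point in relative position $\varpi_x^\mu$ has Euler characteristic $\dim V_\mu$ \cite{Lus}. For $\gamma$ elliptic and $w\in X_*(T)\rtimes W$, put
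\[
(T_Vf)(g,\gamma)=\int_{\Gr_x(g)^\gamma}\chi(\IC_{V,g'})f(g',\gamma),\qquad
(J_wf)(g,\gamma)=\int_{(g\Iw w\Iw/\Iw)^\gamma}f(g',\gamma).
\]
By the Lefschetz formula, these are the operators induced by the Hecke functors on sheaves. For $g=\varpi^\nu g_B$ and $\gamma\in S_c$, we may localize the integrals to the fixed points of $S_c^\circ$. This shows that $T_V$ preserves $\mc M_\lambda$, and that $J_w$ changes the differential $\lambda-\rho$ by the image of $w$ in $W$.

\subsection{Constant terms}\label{ss:constant}
Let $U$ be a unipotent group over $F$. A \emph{lattice subgroup} of $U(\A)$ is the exponential of an $\mathbb O$-lattice which is closed under the bracket. For two of them $U_0\subset U_1$, the quotient $U_1/U_0$ is a complex affine space. Let $\varphi$ be a constructible function on $U(F)\backslash U(\A)/U_0$. Its \emph{mean} is $\int_{U_1/U_0}\varphi$, where $U_1\supset U_0$ is any lattice subgroup with $U(F)U_1=U(\A)$.

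The mean does not depend on $U_1$. Indeed, if $U_1\subset U_2$, then every coset in $U_2/U_1$ meets $U(F)$. The integral over the fibers of $U_2/U_0\to U_2/U_1$ is therefore constant, and $\chi(U_2/U_1)=1$. Since every element of $U(\A)$ lies in some $U_2$, the mean is invariant under right translation.

Let $f\in\mc M_\lambda$ and $\gamma\in S(\R)'$. For $g\in\mc G^{\gamma_e}$, let $\bar f(g)$ be the mean of $u\mapsto f(ug,\gamma_e)$ on $U_\gamma(\A)$. For $g\in\mc G^S$ with flag $\beta$, we define the \emph{constant term}
\[
c_f(g,\gamma)=(\gamma_h)_\beta^{\lambda-\rho}\,\bar f(g).
\]
As $S_c^\circ$ centralizes $U_\gamma$, this is locally a multiple of $\gamma_\beta^{\lambda-\rho}$. For $\gamma$ strongly regular, it depends only on the isomorphism class of $(g,\gamma)$.

\begin{proposition}\label{prop:translation}
For $g\in\mc G^S$, let $gw$ be the $S$-fixed point of $g\Iw w\Iw/\Iw$. Then
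\[
c_{J_wf}(g,\gamma)=c_f(gw,\gamma),\qquad c_{T_Vf}(g,\gamma)=\sum_{\mu\in X_*(S)}\dim V_\mu\cdot c_f(\varpi_x^\mu g,\gamma).
\]
\end{proposition}

\begin{proof}
By continuity we may assume that $\gamma_e$ is generic. Choose a Borel subgroup $SN_1$ of $G_\C$ containing $U_\gamma$. Then $N_1^{\gamma_e}=U_\gamma$, so the Iwasawa decomposition gives
\[
\mc G^{\gamma_e}=\coprod_{g'\in\mc G^S}U_\gamma(\A)g'.
\]
The function $\bar f$ is constant on each of these pieces. It is therefore invariant under $S(\C)$ acting at any one place. By Fubini,
\[
\overline{T_Vf}(g)=\int_{\Gr_x(g)^{\gamma_e}}\chi(\IC_{V,g'})\bar f(g').
\]
Localizing with respect to $S(\C)$ gives the second formula. The same argument at $\infty$ gives the first.
\end{proof}

We next recover $f$ from $c_f$. For $E=\varpi^\nu g_B$, let $\Psi_E$ consist of the real roots $\alpha$ such that either $\langle\alpha,\nu\rangle>0$, or $\langle\alpha,\nu\rangle=0$ and $\alpha$ is a root of $B$. Put
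\[
\Omega_E=\{\gamma\in S(\R)\mid|\alpha(\gamma)|<1\text{ for all }\alpha\in\Psi_E\}.
\]
These depend only on the pair $(E,S)$. We call $(\gamma,\nu)$ \emph{acceptable} if $|\alpha(\gamma)|<1$ for all roots with $\langle\alpha,\nu+\sigma\nu\rangle>0$. For $\gamma\in G_b(\R)$, this means that $\gamma$ contracts $\mf n$.

\begin{lemma}\label{lem:stalk}
We have $c_f(E,\gamma)=f(E,\gamma)$ on $\Omega_E$. The set $\Omega_E$ meets each component of $S(\R)$ in a connected set, which contains a non-empty open set of acceptable elements.
\end{lemma}

\begin{proof}
For a real root $\alpha$, the stabilizer of $E$ in the root subgroup is the lattice of $\mc O(n_\alpha\infty)$. Here $n_\alpha=\langle\alpha,\nu\rangle$ if $\alpha$ is a root of $B$, and $n_\alpha=\langle\alpha,\nu\rangle-1$ otherwise. For $\alpha\in\Psi_E$ we have $n_\alpha\ge0$, so $H^1(X,\mc O(n_\alpha\infty))=0$. Hence, for $\gamma\in\Omega_E$, we may compute the mean with $U_1$ equal to the stabilizer of $E$, and the integrand is constant.

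The set $\Omega_E$ is the product of $S_c$ and a convex cone. The cone contains the acceptable element $\exp(-k(\nu+\sigma\nu)-(\eta+\sigma\eta))$, for $\eta$ strictly $B$-dominant and $k\gg0$.
\end{proof}

\subsection{The character and the stalks}
For a bundle $\mc E$ with a strongly regular automorphism $\gamma$, we define the \emph{character} of $f\in\mc M$ by
\[
\Theta_f(\mc E,\gamma)=\sum_{\gamma\beta=\beta}c_f((\mc E,\beta),\gamma)/d(\gamma_\beta).
\]
Proposition \ref{prop:translation} gives
\begin{equation}\label{eq:lefschetz}
\Theta_{T_Vf}(\gamma,\nu)=\sum_{\mu\in X_*(S)}\dim V_\mu\cdot\Theta_f(\gamma,\nu+\mu).
\end{equation}

\begin{proposition}\label{prop:stalks}
\begin{enumerate}
\item For $f\in\mc M_\lambda$ and $b\in B(G)$, there is a unique $\pi_b(f)\in K(G_b)_\lambda$ with $|D_L|^{1/2}\pi_b(f)=|D_G|^{1/2}\Theta_f(\mc E_b,\cdot)$ on acceptable elements. For $b$ basic, it is the virtual character \eqref{eq:SV}.
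\item The map $f\mapsto(\pi_b(f))_b$ from $\mc M_\lambda$ to $\mc K_\lambda$ is surjective. It is bijective if $\lambda$ is regular.
\item If $f\in\mc M$ and $\pi_b(f)=0$ for all $b$, then $\Theta_f=0$.
\end{enumerate}
Consequently, $\Theta_f$ and $T_V$ are well defined on $\mc K_\lambda$.
\end{proposition}

\begin{proof}
Let $\gamma\in G_b(\R)$ be acceptable. By Lemma \ref{lem:points} for $L$, we may write $(\mc E_b,\gamma)=(\gamma,\nu)$ with $S\subset L$ and $(\nu+\sigma\nu)/2=\nu_b$. All roots of $U_\gamma$ satisfy $\langle\alpha,\nu\rangle\ge0$, so we may take $U_1=\varpi^\nu U_\gamma(\mathbb O)\varpi^{-\nu}$. The mean then becomes the integral over the orbit $U_\gamma(\C)\beta$ in the flag variety of $\mc E_b$.

For $k\ge1$, the sections of $\mc O(k\infty)$ surject onto the fiber at $\infty$. Thus $(U_\gamma\cap N)(\C)$ acts through automorphisms of $\mc E_b$ which commute with $\gamma_e$, and we may integrate over $(U_\gamma\cap L)(\C)\beta$ instead.

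The flags fixed by $\nu_b$ form a disjoint union of copies $\mc B_w$ of the flag variety of $G_b$, indexed by $W_L\backslash W$. For $\beta\in\mc B_w$ we have
\[
d(\gamma_\beta)=\kappa_w(\gamma_\beta)\,d_L(\gamma_\beta)\det(1-\gamma\mid\mf n),
\]
where $\pm\kappa_w$ is an algebraic character. On acceptable elements,
\begin{equation}\label{eq:disc}
|D_G/D_L|^{1/2}=\delta_Q^{-1/2}\det(1-\gamma\mid\mf n).
\end{equation}
Hence we may take $\pi_b(f)$ to be $\delta_Q^{-1/2}$ times the sum of the characters \eqref{eq:SV} of the functions $\kappa_w^{-1}f|_{\mc B_w}$. Uniqueness holds because a virtual character is an exponential sum along $\gamma\exp(-t\nu_b)$, and these elements are acceptable for $t\gg0$. This proves (1).

The functions $f|_{\mc B_w}$ can be prescribed arbitrarily, by pulling them back to the $Q(\C)$-orbits of flags. As $w$ varies, they account for all infinitesimal characters over $\lambda$. So (C4) gives the surjectivity in (2).

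For (3), note that $d(t)/d(w^{-1}t)$ is an algebraic character up to sign. Multiplication by an algebraic character of $\gamma_\beta$ preserves $\mc M$ and commutes with constant terms. By Proposition \ref{prop:translation}, the element
\[
f^\natural=\sum_{w\in W}\frac{d(\gamma_\beta)}{d(w^{-1}\gamma_\beta)}J_wf
\]
has constant term $d(\gamma_\beta)\Theta_f$. If all $\pi_b(f)$ vanish, this constant term is zero on acceptable elements. Then $f^\natural=0$ by Lemma \ref{lem:stalk}, and so $\Theta_f=0$.

Finally, if $\lambda$ is regular, the terms of $\Theta_f$ have distinct exponents. So $\Theta_f=0$ forces $c_f=0$, and hence $f=0$.
\end{proof}

\section{Review of the basic correspondence}

\subsection{Geometric parameters}\label{ss:parameters}
We follow \cite[Chapters 5--7]{ABV}. An $L$-parameter is the same as a pair $(y,\lambda)$, with $y\in\wh Gj$ and $\lambda\in\Lie\wh G$ semisimple, such that $y^2=\exp(2\pi i\lambda)$ and $\lambda$ commutes with $\mathrm{Ad}(y)\lambda$. The \emph{flat} $\Lambda$ of $\lambda$ is the affine space through $\lambda$ directed by the eigenspaces of $\mathrm{ad}\lambda$ with positive integral eigenvalues. A \emph{geometric parameter} is a pair $(y,\Lambda)$ with $y^2=\exp(2\pi i\lambda)$, no commutation being required.

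For a fixed infinitesimal character, geometric parameters form a variety with finitely many $\wh G$-orbits. These orbits correspond bijectively to the classes of $L$-parameters. The stabilizer of the point attached to $\phi$ is the semidirect product of $S_\phi$ and a unipotent group. We write $\phi'\le\phi$ if the orbit of $\phi'$ lies in the closure of that of $\phi$.

\subsection{Coherent families}
For $\phi\in\Phi(G)$, let $S\Theta_\phi$ be the character induced from the sum of the discrete $L$-packet on a minimal Levi subgroup through which $\phi$ factors.

A \emph{marked parameter} is a triple $\xi=(y,\wh B,\lambda)$, where $y\in\wh Gj$ is semisimple, $\wh B$ is a Borel subgroup containing $y^2$, and $\lambda\in\Lie\wh T$ satisfies $(y^2)_{\wh B}=\exp(2\pi i\lambda)$. For $\mu\in X^*(T)$, put $\xi+\mu=(y,\wh B,\lambda+\mu)$. We call $\xi$ \emph{dominant} if no positive root takes a negative integral value on $\lambda$.

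There is a $y$-stable maximal torus $\wh S\subset\wh B$ containing $y^2$, unique up to conjugation by $Z_{\wh B}(y)$. Lifting $\lambda$ to $\Lie\wh S$ gives an $L$-parameter $\phi_\xi$. It factors through the $L$-group of a Levi subgroup $M$, where the roots of $\wh M$ are those with $y\alpha=-\alpha$. Let $\Psi$ be the set of $\wh B$-positive roots of $\wh M$. If $\lambda$ is strictly $\Psi$-dominant, then $\phi_\xi$ is discrete for $M$ and we put $I(\xi)=S\Theta_{\phi_\xi}$. In general we define $I(\xi)$ by coherent continuation. Thus $I(\xi)$ depends only on $y$, $\wh S$, $\Psi$ and the lift of $\lambda$.

We use the translation principle for $L$-packets in the following form (\cite[\S4.3]{She}, \cite[Chapter 16]{ABV}).

\smallskip\noindent(I1) For strongly regular $\gamma$, we have $I(\xi+\mu)(\gamma)=\sum_{B\ni\gamma}a_B(\xi,\gamma)\mu(\gamma_B)$, where $|D_G|^{1/2}a_B$ is locally a multiple of $\gamma_B^\lambda$.

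\smallskip\noindent(I2) If $\xi$ is dominant, possibly singular, then $I(\xi)=S\Theta_{\phi_\xi}$.

\subsection{Endoscopic transfer}
Let $s\in S_\phi$ be semisimple. The associated endoscopic datum has $\wh H=Z_{\wh G}(s)^\circ$ and $\mc H=\wh H\phi(W_\R)$. If $\mc H$ is not an $L$-group, we replace $H$ by a $z$-extension and fix a central character as usual. We suppress this from the notation, together with the central shift between the infinitesimal characters of $\phi$ and $\phi_H$.

Let $\gamma\in G(\R)$ be strongly regular with centralizer $S$. The stable classes of norms $\gamma_H$ of $\gamma$ correspond to the Galois stable $\wh H$-classes of embeddings $\iota\colon\wh S\to\wh H$ lying in the canonical $\wh G$-class. Put $s_{\gamma_H}=\iota^{-1}(s)\in\wh S^\Gamma$. Let $\Delta$ be the Whittaker normalized transfer factor of \cite{Kal}, without the term $\Delta_{IV}$. Define
\begin{equation}\label{eq:Phi}
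\Phi^G_{\phi,s}(\gamma,\nu)=|D_G(\gamma)|^{-1/2}\sum_{\gamma_H}\Delta(\gamma_H,\gamma)\,\nu(s_{\gamma_H})\,(|D_H|^{1/2}S\Theta_{\phi_H})(\gamma_H).
\end{equation}
Since $\Delta(\gamma_H,\gamma')=\Delta(\gamma_H,\gamma)\langle\inv(\gamma,\gamma'),s_{\gamma_H}\rangle$, Lemma \ref{lem:points} shows that this depends only on the isomorphism class of $(\gamma,\nu)$. Locally, $\Delta$ is a multiple of the exponential of the central shift \cite{She}. It restricts to the corresponding transfer factors of Levi subgroups (see for instance \cite[Proposition 5.3]{BM}).

If $b$ is basic, \eqref{eq:Phi} is the normalized transfer to $G_b$. Shelstad's character identities, in the form of \cite[\S5.6]{Kal} and \cite[\S4.5]{KT}, say that
\begin{equation}\label{eq:basic}
\Phi^G_{\phi,s}(\mc E_b,\cdot)=\sum_{\pi\in\Pi_\phi(G_b)}\tr(s\mid\tau_\pi)[\pi]\qquad(b\text{ basic}).
\end{equation}
They are stated there for tempered $\phi$, and extend to standard modules by twisting and parabolic induction. The map $(b,\pi)\mapsto\tau_\pi$ is a bijection onto $\Irr(S_\phi/(S_\phi\cap\wh G_{\mathrm{der}})^\circ)$, and $S_\phi^\circ$ acts on $\tau_\pi$ by the character with differential $\nu_b\in X^*(\wh G)_{\mathbb Q}$; see \cite[\S3]{BMO}.

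\section{The construction of eigenvectors}\label{s:construction}

\begin{theorem}\label{thm:existence}
There is a unique $\mc F_{\phi,s}\in\mc K_\lambda$ whose character is $\Phi^G_{\phi,s}$. It satisfies $T_V\mc F_{\phi,s}=\tr(s\mid V)\mc F_{\phi,s}$.
\end{theorem}

\begin{proof}
Uniqueness is clear, and the eigenvalue follows from \eqref{eq:lefschetz} and \eqref{eq:Phi}. We prove existence, conjugating so that $s\in\wh T$ and $\lambda\in\Lie\wh T$.

Suppose first that $\lambda$ is regular. Separating exponents, we can write uniquely
\[
\Phi^G_{\phi,s}(\mc E,\gamma)=\sum_\beta c((\mc E,\beta),\gamma)/d(\gamma_\beta),
\]
with $c$ locally a multiple of $\gamma_\beta^{\lambda-\rho}$. The exponent belonging to $B$ occurs only for the norm given by the isomorphism $\wh S\cong\wh T$ that $B$ defines. Therefore
\begin{equation}\label{eq:twist}
c(\varpi^\nu g_B,\gamma)=\nu_B(s)\,c(g_B,\gamma).
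\end{equation}
By \eqref{eq:basic}, the $c(g_B,\cdot)$ are the coefficients of a virtual character of $G(\R)$. In particular, $c$ extends to $S(\R)'$ by (C1). By Lemma \ref{lem:stalk}, the restriction of $c(E,\cdot)$ to $\Omega_E$ extends uniquely to a function $f(E,\cdot)$ satisfying \eqref{eq:rule}. This defines $f\in\mc M_\lambda$, and $c':=c-c_f$ vanishes on every $\Omega_E$. We must show that $c'=0$.

For $\mu\in X_*(T)$, consider the function on $G(\R)$ given by
\[
\Theta^\mu(\gamma)=\sum_{B\ni\gamma}c'(g_B\varpi^\mu,\gamma)/d(\gamma_B).
\]
By \eqref{eq:twist} and Proposition \ref{prop:translation}, it is the restriction of $\mu(s)\Phi^G_{\phi,s}-\Theta_{J_\mu f}$ to the trivial bundle. So it is a virtual character with infinitesimal character $\lambda$.

We now argue by induction on the split rank of $S$. If $c'$ vanishes for all tori of smaller split rank, then so does each $\Theta^\mu$. By (C1), each $c'(g_B\varpi^\mu,\cdot)$ is then analytic on $S(\R)$ up to sign. It vanishes on an open subset of each component, hence everywhere. Thus $c'=0$ and $\Theta_f=\Phi^G_{\phi,s}$.

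Now let $\lambda$ be arbitrary, with $\mathrm{Re}\,\lambda$ dominant, and write $S\Theta_{\phi_H}=I(\xi)$ accordingly. Let $\Phi_\mu$ be given by \eqref{eq:Phi} with $I(\xi+\mu)$ in place of $S\Theta_{\phi_H}$. Take $\mu\in X^*(T)$ strictly dominant, so that $\Phi_\mu=\Theta_f$ for some $f$. Let $V'$ be the irreducible representation of $G_\C$ with lowest weight $-\mu$. By (I1),
\[
\Theta_{\mathrm{ch}(V')f}=\mathrm{ch}(V')\Phi_\mu=\sum_\kappa\dim V'_\kappa\cdot\Phi_{\mu+\kappa}.
\]
Each $\mu+\kappa$ is a sum of positive roots. Comparing the lengths of real parts, we see that $\lambda+\mu+\kappa\in W\lambda$ only for $\kappa=-\mu$. Hence $\Phi_0=\Phi^G_{\phi,s}$ is the character of the component of $\mathrm{ch}(V')f$ in $\sum_{w}\mc M_{w\lambda}$.
\end{proof}

\section{Endoscopic character identity}\label{s:eci}

\subsection{Parabolic reductions of a parameter}\label{ss:reductions}
Let $Q=LN$ be a standard parabolic subgroup, let $\phi$ correspond to $(y,\Lambda)$, and let $\wh P\in\mc P_Q^y$. In $Z_{\wh G}(y^2)^\circ$, the stabilizers of $\wh P$ and of $\Lambda$ are parabolic subgroups, so they share a maximal torus. Hence $\Lambda$ meets $\Lie\wh P$. Projecting $y$ and an element of $\Lambda\cap\Lie\wh P$ to the Levi quotient gives a geometric parameter of $L$, whose class we call $\phi_{\wh P}\in\Phi(L)$. If $s\in S_\phi\cap\wh P$, its projection stabilizes this geometric parameter. It thus defines a conjugacy class $s_{\wh P}$ in $S_{\phi_{\wh P}}$.

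Similarly, a marked parameter $\xi$ has a reduction $\xi_{\wh P}$. Its Borel subgroup is the image of $\wh B\cap\wh P$, and $\lambda$ is transported through a maximal torus of $\wh B\cap\wh P$. If $\xi$ is dominant, then $\xi_{\wh P}$ is dominant with parameter $(\phi_\xi)_{\wh P}$.

\subsection{The stable case}
For a simple root $\alpha$ of $\wh G$, let $w_\alpha$ be the reflection, and let $\ell$ be the projective line of type $\alpha$ through $\wh B$ in the flag variety. We call a function $R$ of marked parameters \emph{invariant} if, for all $\alpha$,
\begin{equation}\label{eq:invariant}
R(y,\wh B,\lambda)=\int_{\ell^{y^2}\smallsetminus\{\wh B\}}R(y,\wh B',w_\alpha\lambda).
\end{equation}
Part (1) of the next lemma is a form of the Hecht--Schmid identities, as they appear in Vogan duality \cite{Vog}. We write $I_L$ for the function $I$ of the group $L$.

\begin{lemma}\label{lem:invariant}
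\begin{enumerate}
\item The function $I$ is invariant.
\item The function $\xi\mapsto\int_{\mc P_Q^y}I_L(\xi_{\wh P})$ is invariant.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose $\wh S$ as before. If $y\alpha\ne-\alpha$, the torus $(\wh S^y)^\circ$ acts non-trivially on $\ell$. The integral localizes to the second Borel subgroup in $\ell$ that contains $\wh S$. There $\Psi$ and the lift of $\lambda$ are unchanged, which proves \eqref{eq:invariant}.

Suppose that $y\alpha=-\alpha$. Then $y$ acts as an involution on the $\mf{sl}_2$ of $\alpha$, and $\alpha(\lambda)\in\Z$. The induced involution of $\ell$ has two fixed points $\wh B_\pm$. Their complement is isomorphic to $\C^\times$ and is one orbit of a torus commuting with $y$. By the first case, $I(y,\wh B_-,w_\alpha\lambda)=I(y,\wh B_+,\lambda)$. So \eqref{eq:invariant} says that
\[
A(\lambda)+A(w_\alpha\lambda)=0,\qquad\text{where }A(\lambda)=I(y,\wh B,\lambda)-I(y,\wh B_+,\lambda).
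\]
Passing to a $z$-extension, we may assume that $G_{\mathrm{der}}$ is simply connected. Then $\lambda+X^*(T)$ contains a point $\lambda_0$ of the wall $\alpha=0$. On this wall the two marked parameters have the same $L$-parameter, so $A$ vanishes at its dominant points by (I2).

Write $A(\lambda_0+\mu)(\gamma)=\sum_Ba_B\mu(\gamma_B)$ using (I1). For $\gamma$ in general position, two of the characters $\mu\mapsto\mu(\gamma_B)$ agree on the wall only if they differ by $w_\alpha$. The coefficients of each such pair therefore have sum zero, which is the required identity.

(2) We prove \eqref{eq:invariant} for each fixed $\wh P$. Consider the map from $\ell$ to the flag variety of the Levi quotient. If it is an isomorphism onto a line, we apply (1) for $L$.

Otherwise the map is constant, and the relative position to $\wh P$ divides $\ell$ into a point and an affine line. On the part not containing $\wh B$, the reduction of $(y,\wh B',w_\alpha\lambda)$ is $\xi_{\wh P}$, and the $y^2$-fixed locus has Euler characteristic $1$. On the other part the integrand is also constant, and the fixed locus with $\wh B$ removed has Euler characteristic $0$.
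\end{proof}

\begin{theorem}\label{thm:jacquet}
For every $\phi\in\Phi(G)$ we have $J_QS\Theta_\phi=\int_{\mc P_Q^y}S\Theta_{\phi_{\wh P}}$.
\end{theorem}

\begin{proof}
Fix a strongly regular $\gamma\in L(\R)$ contracting $\mf n$. Take $\zeta\in X_*(A_L)$ negative on the roots of $N$, and put $\gamma_t=\gamma\exp(t\zeta)$ for $t\ge0$. By (C2) and (I2), it suffices to prove the vanishing of
\[
R(\xi,t)=(|D_G|^{1/2}I(\xi))(\gamma_t)-\int_{\mc P_Q^y}(|D_L|^{1/2}I_L(\xi_{\wh P}))(\gamma_t).
\]
By (I1), there is a unique expansion
\[
R(\xi+\mu,t)=\sum_{B\ni\gamma}R_B(\xi)\,\mu(\gamma_B)\,e^{t\langle\lambda+\mu,\zeta_B\rangle}.
\]
Lemma \ref{lem:invariant} expresses $R_B$ as an integral of $R_{B'}$ whenever $B$ and $B'$ are adjacent. It is thus enough to show that $R_B=0$ when $\zeta_B$ is the dominant conjugate $\zeta^+$ of $\zeta$. Since the characters $\mu\mapsto\mu(\gamma_B)$ are distinct, this follows once we show that
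\begin{equation}\label{eq:growth}
R(\xi,t)=o(e^{t\,\mathrm{Re}\langle\lambda,\zeta^+\rangle})\quad(t\to\infty)\qquad\text{whenever $\mathrm{Re}\,\lambda$ is strictly dominant.}
\end{equation}

Let $\wh P_0\in\mc P_Q$ be the member containing $\wh B$. In the integral, the term of $\wh P$ is a multiple of $e^{t\langle\lambda,\zeta'\rangle}$ with $\zeta'\in W\zeta^+$, and $\zeta'=\zeta^+$ only for $\wh P=\wh P_0$. So only $\wh P_0$ matters in \eqref{eq:growth}, and it occurs exactly when $y$ normalizes it.

On the other side, $I(\xi)$ is induced from a sum $\Theta_M$ of essentially discrete series characters. By Harish-Chandra's bound, $|D_M|^{1/2}|\Theta_M|$ is at most a constant times the positive character with differential $\mathrm{Re}(\lambda+y\lambda)/2$. Each term of (C3) is therefore
\begin{equation}\label{eq:bound}
O(e^{t\,\mathrm{Re}\langle\lambda,\zeta'+y\zeta'\rangle/2}),
\end{equation}
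where $\zeta'\in X^*(\wh S)$ corresponds to $g\zeta g^{-1}$. Both $\zeta'$ and $y\zeta'$ lie in $W\zeta^+$. The term is negligible unless both equal $\zeta^+$, and in that case $y$ normalizes $\wh P_0$.

It remains to treat the case where $y$ normalizes $\wh P_0$. Then $I(\xi)=\Ind_L^GI_L(\xi_{\wh P_0})$. In (C3) for this induction, the trivial coset cancels the term of $\wh P_0$. Every other coset has $g\zeta g^{-1}\ne\zeta$. As $\zeta$ is central in $L$ and corresponds to $\zeta^+$, such a coset gives terms \eqref{eq:bound} with $\zeta'\ne\zeta^+$. This proves \eqref{eq:growth}.
\end{proof}

\begin{example}
Let $G=\mathrm{SO}(3,2)$, let $Q=B_0$, and let $\phi$ be discrete. The centralizer of $y$ in $\mathrm{Sp}_4$ is $\GL_2$, and $\mc P_Q^y$ consists of four rational curves of bidegrees $(1,0)$, $(1,0)$, $(1,2)$, $(1,2)$. They are transverse to the Bruhat cells defined by $\lambda$. The Euler characteristic of the intersection is $4$ for each of the two cells of codimension one, and $0$ for every other cell. These are the stable discrete series constants of type $B_2$ \cite{Herb}.
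\end{example}

\subsection{The general case}

\begin{proposition}\label{prop:eci}
Let $\gamma\in L(\R)$ be strongly regular in $G$ and contract $\mf n$. For every $\nu\in X_*(S)$,
\[
(|D_G|^{1/2}\Phi^G_{\phi,s})(\gamma,\nu)=\int_{\mc P_Q^{y,s}}(|D_L|^{1/2}\Phi^L_{\phi_{\wh P},s_{\wh P}})(\gamma,\nu).
\]
\end{proposition}

\begin{proof}
The variety $\mc P_Q^s$ is a finite union of $\wh H$-orbits $Z$. The map $\wh P\mapsto\wh P\cap\wh H$ identifies each of them with a flag variety of $\wh H$. If $Z$ is stable under $y\in\mc H$, then $Z=\mc P_{Q_Z}$ for a standard parabolic subgroup $Q_Z=H_ZN_Z$ of $H$. Projection to Levi quotients makes $H_Z$ an endoscopic group of $L$.

An embedding $\iota\colon\wh S\to\wh H$ carries the coroots of $Q^{\op}$ to the roots of a member of $\mc P_Q^s$. In this way each norm of $\gamma$ determines a $y$-stable orbit $Z$. The norms belonging to $Z$ are exactly the norms in $H_Z$ of $\gamma\in L(\R)$. They contract $\mf n_Z$, because the roots of $N_Z$ are among those of $N$. By (C2), the left-hand side equals
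\begin{equation}\label{eq:sumZ}
\sum_Z\ \sum_{\gamma_H\in H_Z(\R)}\Delta(\gamma_H,\gamma)\,\nu(s_{\gamma_H})\,(|D_{H_Z}|^{1/2}J_{Q_Z}S\Theta_{\phi_H})(\gamma_H).
\end{equation}
We now apply Theorem \ref{thm:jacquet} to $H$. A flat for $\wh H$ lies in the corresponding flat for $\wh G$, and likewise for the Levi quotients. So for $\wh P\in Z^y$, the reduction of $\phi_H$ along $\wh P\cap\wh H$ is the endoscopic parameter attached to $(\phi_{\wh P},s_{\wh P})$. The term of $Z$ thus becomes the integral of $|D_L|^{1/2}\Phi^L_{\phi_{\wh P},s_{\wh P}}$ over $Z^y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eci}]
Take $(\gamma,\nu)$ to be an acceptable element of $G_b(\R)$. Then \eqref{eq:sumZ} shows that the $b$-component of the element $\mc F_{\phi,s}$ of Theorem \ref{thm:existence} is
\begin{equation}\label{eq:trans}
\Trans_H^{G_b}S\Theta_{\phi_H}:=\sum_Z\Trans_{H_Z}^{G_b}J_{Q_Z}S\Theta_{\phi_H},
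\end{equation}
in agreement with the introduction. Since $\nu$ is basic for $L$, the theorem follows from Proposition \ref{prop:eci} and from \eqref{eq:basic} for $L$.
\end{proof}

\section{Monodromy}\label{s:monodromy}

\subsection{Definition of $T_V^{(n)}$}
Let $r_\theta$, for $\theta\in\R$, be the automorphism of $F$ with $r_\theta z=e^{i\theta}z$. Let $x$ be the closed point $\{z=\pm1\}$. As $\theta$ runs from $0$ to $\pi$, the rotations carry $x$ once around the M\"obius band. The element $r_\pi$ acts on $\Gr_x$ as complex conjugation.

The group $G(F)\rtimes\R$ acts on $\mc G$, and $\R$ fixes each $\varpi^\nu g_B$. The homomorphism $\gamma\mapsto\gamma_\beta$ extends to the stabilizers in this larger group. Each $f\in\mc M_\lambda$ extends uniquely to these stabilizers subject to \eqref{eq:rule}. The extension is invariant under $G(F)\rtimes\R$, and
\begin{equation}\label{eq:rotation}
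f(\varpi^\nu g_B,\gamma r_\theta)=e^{i\theta\langle\lambda-\rho,\nu_B\rangle}f(\varpi^\nu g_B,\gamma)\qquad(\gamma\in S(\R)).
\end{equation}

Let $V$ be a representation of ${}^LG$. By \cite{MV}, we have $H^*(\Gr_x,\IC_V)=V$ and $V_\mu=H_c^*(N_0(F_x)\varpi_x^\mu,\IC_V)$. Under geometric Satake, complex conjugation acts on $\wh G$ as conjugation by
\[
y_0:=\exp(-\pi i\rho)j
\]
\cite[Appendix]{Zhu}. We let $r_\pi$ act on $\IC_V$ so that it induces $y_0$ on $V$. This amounts to the usual choice of a half Tate twist. We define $T_V^{(n)}f\in\mc M_\lambda$ by requiring that
\[
(T_V^{(n)}f)(g,\tilde\gamma)=\int_{\Gr_x(g)^{\tilde\gamma}}\tr(\tilde\gamma\mid\IC_{V,g'})\,f(g',\tilde\gamma)
\]
for all elliptic $\tilde\gamma\in G(F)r_{n\pi}$ fixing $g$. The rotations give the parallel transport of the Hecke functor along the orbit of $x$. By the Lefschetz formula, $T_V^{(n)}$ is therefore the trace of the $n$-th power of the monodromy, and $T_V^{(0)}=T_V$.

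\subsection{Twisted constant terms}
Let $P=MU_P$ be a standard parabolic subgroup and let $S$ be an elliptic maximal torus of $M$. We regard $\mu\in X_*(A_M)$ as a character of ${}^LM$ which is trivial on $j$. Let $V[\mu]\subset V$ be the subspace on which $Z(\wh M)$ acts by $\mu$.

\begin{proposition}\label{prop:twisted}
Let $f\in\mc M_\lambda$ and let $\gamma\in S(\R)$ contract $\mf u_P$. Then $c_{T_V^{(n)}f}(\varpi^\nu g_B,\gamma)$ equals
\[
\begin{cases}
\displaystyle\sum_{\mu\in X_*(S)}\dim V_\mu\cdot e^{n\pi i\langle\lambda,\mu_B\rangle}c_f(\varpi^{\nu+\mu}g_B,\gamma)&\text{if $n$ is even,}\\[3ex]
\displaystyle\sum_{\mu\in X_*(A_M)}\tr(y_0^n\mid V[\mu])\,e^{n\pi i\langle\lambda-\rho,\mu_B\rangle}c_f(\varpi^{\nu+\mu}g_B,\mu(-1)\gamma)&\text{if $n$ is odd.}
\end{cases}
\]
\end{proposition}

\begin{proof}
We may assume that $\gamma_e$ has finite order and that $\gamma_e^2$ is generic. Let $U\subset U_P$ be generated by the real root subgroups. The element $\tilde\gamma=\gamma_er_{n\pi}$ acts on $U(\A)$ with order at most two. For $g\in\mc G^{\tilde\gamma}$ put
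\[
\bar f(g,\tilde\gamma)=\chi(Y)^{-1}\int_Yf(ug,\tilde\gamma),\qquad Y=U_1^{\tilde\gamma}/U_0^{\tilde\gamma},
\]
where $U_0\subset U_1$ are as in \S\ref{ss:constant} and are $\tilde\gamma$-stable. Here $Y$ is a real affine space. We have $U(F)^{\tilde\gamma}U_1^{\tilde\gamma}=U(\A)^{\tilde\gamma}$, since finite groups have no cohomology in unipotent groups. As before, $\bar f$ is independent of choices and is $U(\A)^{\tilde\gamma}$-invariant. For $n=0$ it is the mean used to define $c_f$.

We claim that $\bar f$ satisfies \eqref{eq:rotation} for $\gamma_er_{n\pi}$. Let $g=\varpi^\nu g_B$, and take $U_1=\varpi^\eta U(\mathbb O)\varpi^{-\eta}$ with $\eta\in X_*(A_M)$ very dominant. Both sides are then integrals over fixed loci in the complex affine space $U_1g$. We localize them with respect to the rotations. The common fixed locus of $\gamma_e$ and $\R$ is connected, so $(r_\theta)_\beta$ is constant on it. The claim now follows from \eqref{eq:rule}.

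By Fubini,
\[
\overline{T_V^{(n)}f}(g,\tilde\gamma)=\int_{\Gr_x(g)^{\tilde\gamma}}\tr(\tilde\gamma\mid\IC_{V,g'})\,\bar f(g',\tilde\gamma).
\]
If $n$ is even, $r_{n\pi}$ acts trivially on $\mc G$, and on $\IC_V$ by the central element $\exp(-n\pi i\rho)$. We conclude as in Proposition \ref{prop:translation}, using the claim and the equality $e^{-2n\pi i\langle\rho,\mu_B\rangle}=1$.

Let $n$ be odd. Taking fixed points first under $\gamma_e^2$ and then under $\tilde\gamma$, we find
\[
\Gr_x^{\tilde\gamma}=\coprod_{\mu\in X_*(A_M)}U(F_x)^{\tilde\gamma}\varpi_x^\mu .
\]
The function $\bar f$ is constant on each piece. The piece indexed by $\mu$ is the fixed locus in $U_P(F_x)\Gr_M^\mu$, where $\Gr_M^\mu$ is the component of $\varpi_x^\mu$ in the Grassmannian of $M$. The compactly supported cohomology of $\IC_V$ on this set is $V[\mu]$. The connected group $M(\C)$, which contains $\gamma_e$, acts trivially on it. By the Lefschetz formula, the piece contributes
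\[
\tr(y_0^n\mid V[\mu])\,\bar f(\varpi_x^\mu g,\tilde\gamma).
\]
The function $v=z-z^{-1}\in F$ has divisor $x-\infty$, and $r_\pi v=-v$. So $\mu(v)\in S(F)$ carries $(\varpi_x^\mu g,\tilde\gamma)$ to $(\varpi^{\nu+\mu}g_B,\mu(-1)\tilde\gamma)$. The claim gives the result.
\end{proof}

\subsection{Proof of Theorem \ref{thm:eigen}}
Up to conjugacy, the elements $\gamma$ of Proposition \ref{prop:twisted} are dense in $G(\R)$, so it suffices to compare characters there.

For $n$ even, the proposition says that \eqref{eq:lefschetz} holds with the term of exponent $\lambda$ along $B$ multiplied by $e^{n\pi i\langle\lambda,\mu_B\rangle}$. Thus $T_V^{(n)}$ descends to $\mc K_\lambda$. It multiplies each exponential term of \eqref{eq:Phi} by $\tr(s\exp(n\pi i\lambda)\mid V)=\tr(sy^n\mid V)$.

Let $n$ be odd. For a character $\omega$ of $A_M(\R)$, put $e_\mu(\omega)=\omega(\mu(-1))e^{\pi i\,d\omega(\mu)}$. This equals $1$ when $\omega$ is algebraic. Note that $d(\gamma_B)/\det(1-\gamma\mid\mf u_P)$ transforms under $A_M$ by an algebraic character. Decompose
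\[
\det(1-\gamma\mid\mf u_P)\,\Theta_f(\gamma,\nu)=\sum_\omega\theta_\omega(\gamma,\nu)
\]
into eigenfunctions of $A_M(\R)$. By Proposition \ref{prop:twisted}, $T_V^{(n)}$ replaces $\theta_\omega(\gamma,\nu)$ by
\begin{equation}\label{eq:odd}
\sum_{\mu\in X_*(A_M)}\tr(y_0^n\mid V[\mu])\,e_\mu(\omega)^n\,\theta_\omega(\gamma,\nu+\mu).
\end{equation}
In particular, it descends to $\mc K_\lambda$.

For $\mc F_{\phi,s}$, Proposition \ref{prop:eci} and \eqref{eq:disc} write $\sum_\omega\theta_\omega$ as an integral of functions $\delta_P^{1/2}\Phi^M_{\phi',s'}$, where $(\phi',s')$ is a reduction of $(\phi,s)$. Let $y'$ be the element attached to $\phi'$, and put $h=s'y'^n$. Projection to a Levi quotient preserves traces, so $\tr(h\mid V)=\tr(sy^n\mid V)$.

Every $\nu\in X_*(S)$ is basic for $M$. By \eqref{eq:basic}, $\Phi^M_{\phi',s'}$ transforms under $A_M(\R)$ by the central character $\omega'$ of the packet of $\phi'$. Since $\omega'\circ\mu$ has parameter $\mu\circ\phi'$, we have $e_\mu(\omega')=\mu(y')$. Also $e_\mu(\delta_P^{1/2})=\mu(y_0)^{-1}$, and replacing $\nu$ by $\nu+\mu$ multiplies $\Phi^M_{\phi',s'}$ by $\mu(s')$. So \eqref{eq:odd} multiplies this term by
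\begin{equation}\label{eq:multiplier}
\sum_{\mu\in X_*(A_M)}\mu(h)\,\tr(y_0^n\mid V[\mu]\otimes\mu^{-1}).
\end{equation}
It remains to show that this equals $\tr(h\mid V)$ whenever $\Phi^M_{\phi',s'}$ is non-zero on $S$.

In that case $S$ comes from an elliptic torus of the endoscopic group $H'$ of $(\phi',s')$, and $A_{H'}=A_M$. Properly induced characters vanish on this torus, so $\phi'_{H'}$ is discrete. Hence $h$ normalizes a maximal torus of $\wh M$ and acts by $-1$ on its roots. The weights fixed by $h$ are the elements of $X_*(A_M)$, so
\[
\tr(h\mid V)=\sum_{\mu\in X_*(A_M)}\mu(h)\,\tr(h\mid V[\mu]\otimes\mu^{-1}).
\]
The representations $V[\mu]\otimes\mu^{-1}$ factor through $\wh M_{\mathrm{ad}}\rtimes\{1,j\}$, and we claim that $h$ and $y_0^n$ are conjugate in this group. The principal $\mathrm{PGL}_2$ commutes with $j$, and in it $\exp(-\pi i\rho)$ is conjugate to a representative of the longest Weyl element $w_0$. The existence of $h$ shows that $j$ acts on the roots as $-w_0$. Thus $y_0^n$ also inverts a maximal torus of $\wh M_{\mathrm{ad}}$. All elements of $\wh M_{\mathrm{ad}}j$ with this property are conjugate. So \eqref{eq:multiplier} equals $\tr(h\mid V)$. \qed

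\section{The Kottwitz conjecture}\label{s:kottwitz}

\subsection{The regular pairing}
Let $\pi\in\Pi_\phi(G_b)$, and conjugate $\phi$ so that it is the parameter $\phi_L\in\Phi(L)$ of $\pi$. For semisimple $s\in S_\phi$, put
\begin{equation}\label{eq:reg}
\langle\pi,s\rangle_\reg=\int_{(S_\phi\cdot\wh Q^{\op})^s}\tr(s_{\wh P}\mid\tau_\pi).
\end{equation}
When $s$ centralizes a maximal torus of $S_\phi$, localization turns this into the Weyl group sum which defines the regular pairing in \cite[\S5]{BMO}. If $S_\phi$ is abelian, it centralizes $Z(\wh L)^{\Gamma,\circ}$ and so lies in $\wh L$. In that case $\langle\pi,\cdot\rangle_\reg=\tau_\pi=\iota_{\mf w}(\pi)$.

\begin{lemma}\label{lem:diagonal}
Write $\mc F_{\phi,s}=\sum_\pi a_\pi(\phi,s)[\pi]$, the sum being over all strata.
\begin{enumerate}
\item We have $a_\pi(\phi,s)=0$ unless $\phi_\pi\le\phi$. If $\phi_\pi=\phi$, then $a_\pi(\phi,s)=\langle\pi,s\rangle_\reg$.
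\item The functions $\langle\pi,\cdot\rangle_\reg$ with $\phi_\pi=\phi$ are linearly independent.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Theorem \ref{thm:eci}, $a_\pi(\phi,s)$ is the integral of $\tr(s_{\wh P}\mid\tau_\pi)$ over the $s$-fixed points of $Y=\{\wh P\in\mc P_Q^y\mid\phi_{\wh P}=\phi_L\}$. Let $p=(y,\Lambda)$. For a suitable cocharacter $\eta$ defining $\wh P$, the image of $\phi_{\wh P}$ in $\Phi(G)$ is the class of $p'=\lim_{t\to0}\eta(t)p$. This proves the first assertion.

Suppose that $p'\in\wh Gp$, and let $\wh U$ be the unipotent radical of $\wh P$. The points of $\wh Gp'$ with limit $p'$ form a smooth variety with tangent space $\Lie(\wh U)p'$ at $p'$. The orbit $\wh Up'$ is an open $\eta$-stable neighborhood of $p'$ in this variety, so it is all of it. Hence a $\wh U$-conjugate of $\eta$ fixes $p$.

Write the stabilizer of $p$ as $S_\phi\ltimes R_u$, with $R_u$ unipotent. Its cocharacters are conjugate into $S_\phi$, and it follows that $Y=(S_\phi\ltimes R_u)\cdot\wh Q^{\op}$. The fibers of $Y\to S_\phi\cdot\wh Q^{\op}$ are $R_u$-orbits. Over an $s$-fixed point, the $s$-fixed locus is an orbit of $R_u^s$. It is an affine space on which the integrand is constant, and we obtain \eqref{eq:reg}.

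(2) Fix a rational inner product on $X_*(T)_{\mathbb Q}$ invariant under $W\rtimes\Gamma$. Given a finite linear relation, choose $\pi$ occurring in it with $|\nu_b|$ maximal, and assume that $\phi=\phi_L$. Let $\eta$ be a cocharacter of $Z(\wh L)^\Gamma$ corresponding to a positive multiple of $\nu_b$.

Let $s\in S_\phi\cap\wh L$ be semisimple. Localizing with respect to $\eta$, we see that $\langle\pi',s\eta(t)\rangle_\reg$ is a Laurent polynomial in $t$, with exponents of the form $\langle w\nu_{b'},\eta\rangle$. By the Cauchy--Schwarz inequality, the exponent $\langle\nu_b,\eta\rangle$ arises only when $\nu_{b'}=\nu_b$, and only from the point $\wh Q^{\op}$. Its coefficient therefore gives a relation among the functions $\tr(s\mid\tau_{\pi'})$, for those $\pi'$ with Newton point $\nu_b$ and parameter $\phi_L$. These $\tau_{\pi'}$ are distinct irreducible representations, which is a contradiction.
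\end{proof}

\subsection{Proof of Theorem \ref{thm:kottwitz}}
Fix $\pi'$. The support of $\IC_V$ meets finitely many strata, so only finitely many $m(\pi',\pi)$ are non-zero. By Theorem \ref{thm:eigen} and Lemma \ref{lem:diagonal} (1), every pair $(\phi,s)$ satisfies
\begin{equation}\label{eq:recursion}
\sum_{\phi_\pi=\phi}m(\pi',\pi)\langle\pi,s\rangle_\reg=\tr(sy^n\mid V)\,a_{\pi'}(\phi,s)-\sum_{\phi_\pi<\phi}m(\pi',\pi)\,a_\pi(\phi,s).
\end{equation}
By Lemma \ref{lem:diagonal} (2), this recursion determines all of the numbers $m(\pi',\pi)$ from the Euler integrals of Theorem \ref{thm:eci}.

If $\phi_{\pi'}\not\le\phi$, the same holds for every parameter below $\phi$. By induction the right-hand side of \eqref{eq:recursion} vanishes, which proves (1). For $\phi=\phi_{\pi'}$ the last sum vanishes by (1), which proves (3). When $S_\phi$ is abelian, we obtain (2) by comparing the coefficients of the character $\iota_{\mf w}(\pi)$ in (3). \qed

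\begin{example}
Let $G=\GL_2$, let $V$ be the standard representation, and let $\pi$ be the trivial representation of $G_b(\R)=\mathbb H^\times$, where $\mc E_b$ has slope $1/2$. Then $[\pi]=-1$. The modifications of $\mc O^2$ at $x$ which are isomorphic to $\mc E_b$ form $\mathbb P^1(\C)\smallsetminus\mathbb P^1(\R)$. So the component of $T_V[\pi]$ on $\GL_2(\R)$ is $-(1+\mathrm{sgn}\circ\det)$. This is twice the discrete series of weight two, minus two principal series. The coefficient $2=\dim V$ is the one given by Theorem \ref{thm:kottwitz} (2). The principal series show that lower terms do occur, even between basic strata and for discrete $\phi$.
\end{example}

\end{document}
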